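\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,mathtools,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label={\normalfont(\roman*)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Nat}{\mathbb{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tw}[2]{{}^{#1}\!#2}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Local isomorphism types of simple Kazhdan groups]{Uncountably many local isomorphism types of simple groups with Kazhdan's property (T)}
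\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mathscr{S}$ denote the class of topologically simple, compactly generated, totally disconnected locally compact groups that are not discrete. It was recently shown, using groups acting on trees, that $\mathscr{S}$ meets $2^{\aleph_0}$ local isomorphism classes. We prove that this remains true for the groups in $\mathscr{S}$ with Kazhdan's property (T). Our groups are abstractly simple and hyperbolic, they form a chain, and they share a cocompact lattice. They can be chosen locally pro-$\ell$ for any prime $\ell$, and with the fixed point property on $L^p$-spaces for $p$ up to any given bound.
\end{abstract}
\maketitle

\section{Introduction}

By van Dantzig's theorem, a totally disconnected locally compact group (a \emph{tdlc} group) has arbitrarily small compact open subgroups. These play the part that the Lie algebra plays for a Lie group. Accordingly, two tdlc groups are called \emph{locally isomorphic} if some open subgroup of one is topologically isomorphic to an open subgroup of the other. The comparison of local and global structure is of particular interest for the class $\mathscr{S}$ of non-discrete, compactly generated, topologically simple tdlc groups, which is central to the decomposition theory of Caprace and Monod~\cite{CM11}; see~\cite{CRW17}.

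In 2017, Smith~\cite{Smi17} constructed $2^{\aleph_0}$ non-isomorphic groups in $\mathscr{S}$. In 2026, Giersbach~\cite{Gie26} showed that $\mathscr{S}$ meets $2^{\aleph_0}$ quasi-isometry classes. Castellano, Fari\~na-Asategui, Garciarena, Marchionna, Quick, Reid, Smith, Tornier, Vannacci and Wilson~\cite{C+26} then proved that it meets $2^{\aleph_0}$ local isomorphism classes, answering a question of Caprace.

The groups of~\cite{C+26} act on trees without fixed points, so none of them has Kazhdan's property~(T). The standard Kazhdan groups in $\mathscr{S}$ come from simple algebraic groups of higher rank over local fields and from complete Kac--Moody groups over large finite fields~\cite{DJ02,Mar14}. Both lists are countable. This suggests the following question.

\begin{quote}
{\it Do the groups in $\mathscr{S}$ with property (T) fall into uncountably many local isomorphism classes?}
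\end{quote}

We show that they do.

\begin{thmABC}\label{thm:main}
Let $\ell$ be any prime and let $2\leq p_0<\infty$. There exist a locally finite $\mathrm{CAT}(-1)$ simplicial $2$-complex $\cX$ and closed cocompact subgroups $S_t\leq\Aut(\cX)$, for $t\in\mathbb{R}$, with the following properties.
\begin{enumerate}
\item Each $S_t$ is non-discrete, compactly generated and abstractly simple, and it has an open pro-$\ell$ subgroup.
\item Each $S_t$ has property (T). More generally, every continuous affine isometric action of $S_t$ on an $L^p$-space with $2\leq p\leq p_0$ has a fixed point.
\item If $s\neq t$, then $S_s$ and $S_t$ are not locally isomorphic.
\item If $s<t$, then $S_s\leq S_t$. A single hyperbolic group is a cocompact lattice in all the $S_t$.
\end{enumerate}
\end{thmABC}

Groups in $\mathscr{S}$ are second countable, so the number $2^{\aleph_0}$ is the largest possible. The groups $S_t$ are hyperbolic, compactly presented and mutually quasi-isometric. The bound $p_0$ cannot be dropped for groups as in the theorem: the lattice acts properly on an $\ell^p$-space for large $p$ by a theorem of Yu~\cite{Yu05}, and this action can be induced to $S_t$.

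We start from a hyperbolic Kazhdan group $\Gamma$, generated by two finite groups $P$ and $Q$. We enlarge it by maps that twist the cosets of $Q$ by varying automorphisms, and then impose linear constraints on the twists at a sparse set of scales. This set of scales can be recovered, up to finitely many errors, from any small compact open subgroup.

Several ideas are borrowed. Prescribing local actions goes back to Burger and Mozes~\cite{BM00}, and linear constraints on local actions appear in work of Radu~\cite{Rad17}. Simple automorphism groups of negatively curved complexes with walls were constructed by Haglund and Paulin~\cite{HP98}; like them, we use Tits' commutator argument~\cite{Tit70}. The fixed point argument is a variant of the angle method of~\cite{DJ02,EJ10,Opp17}, and the geometry in Subsection~\ref{sub:levels} is that of Hoda's quadric complexes~\cite{Hod20}. Our constraints are modelled on the Ornstein--Weiss map~\cite{OW87}, and the use of sparse scales follows Bowditch~\cite{Bow98}.

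\section{Preliminaries}

\subsection{Permutation groups}

Groups act on the left, and $\Nat=\{0,1,2,\dots\}$. The automorphism group of a connected locally finite graph is a tdlc group under the permutation topology. A closed subgroup with finitely many orbits on edges is compactly generated.

Let $U$ be a group of homeomorphisms of a Hausdorff space $\Omega$. We call $U$ \emph{micro-supported} if every non-empty open set contains the support of a non-trivial element. A \emph{block} of $U$ is a non-empty regular open set $B$ such that $gB=B$ or $gB\cap B=\varnothing$ for each $g\in U$. We write $U^{(k)}$ for the $k$-closure, in the sense of Wielandt~\cite{Wie69}, of the action of $U$ on its blocks. Thus $U^{(k)}$ consists of the permutations of the set of blocks that agree on any $k$ blocks with some element of $U$.

\begin{thm}[Rubin~\cite{Rub89,Rub96}]\label{thm:rubin}
Let $U$ and $U'$ be micro-supported groups of homeomorphisms of Hausdorff spaces $\Omega$ and $\Omega'$, and let $\varphi\colon U\to U'$ be an isomorphism. Then there is an isomorphism $\Phi$ between the Boolean algebras of regular open subsets of $\Omega$ and $\Omega'$ such that $\Phi(gB)=\varphi(g)\Phi(B)$ for all $g$ and $B$.
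\end{thm}

The map $\Phi$ carries blocks to blocks. Hence, for a micro-supported group $U$, whether or not $U^{(k)}=U^{(k')}$ depends only on the isomorphism type of $U$.

\begin{lem}\label{lem:closure}
Suppose that $U\leq U'$ have the same orbits on $\Omega^k$, where $k\geq2$. Then they have the same blocks, and $U^{(k)}=U'^{(k)}$.
\end{lem}

\begin{proof}
Let $B$ be a block of $U$, and suppose that $g'\in U'$ and $\xi,g'\xi\in B$. Given $\eta\in B$, choose $g\in U$ that agrees with $g'$ on $\xi$ and $\eta$. Then $gB=B$, so $g'\eta\in B$. Thus $g'B\subseteq B$. The same applies to $g'^{-1}$, so $B$ is a block of $U'$. The converse is clear. Finally, if $g\in U$ agrees with $g'\in U'$ on one point from each of $k$ blocks, then $g$ and $g'$ agree on those blocks.
\end{proof}

\subsection{Hyperbolic graphs}

Suppose that a non-elementary hyperbolic group $\Gamma$ acts properly and cocompactly on a connected locally finite graph $\cG$. Let $\overline{\cG}$ be the compactification of the vertex set by the Gromov boundary $\partial\cG$. We use the following standard facts; see~\cite[\S8]{Gro87}.
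\begin{enumerate}[label=(H\arabic*)]
\item A loxodromic automorphism $t$ has fixed points $t^{\pm}\in\partial\cG$, and $t^i\to t^+$ uniformly on compact subsets of $\overline{\cG}\setminus\{t^-\}$.
\item The pairs $(t^+,t^-)$ with $t\in\Gamma$ loxodromic are dense in $\partial\cG\times\partial\cG$.
\item A group of automorphisms whose limit set has more than one point contains a loxodromic element.
\end{enumerate}

\subsection{Products of special linear groups}\label{sub:sl2}

Let $n\geq3$ and let $\KK$ be a finite field with $|\KK|>\max(n,9)$. Fix pairwise independent column vectors $m_1,\dots,m_n\in\KK^2$ and non-zero row vectors $m_k^{\perp}$ with $m_k^{\perp}m_k=0$, and put $N_k=m_km_k^{\perp}$. Then $N_k^2=0$, while $N_{k_1}\cdots N_{k_r}\neq0$ whenever consecutive indices are distinct.

Let $I$ be a finite set, and let $\lambda_1,\dots,\lambda_n\colon I\to\KK^{\ast}$ be functions such that $(\lambda_k,\lambda_{k'})$ is injective on $I$ whenever $k\neq k'$. In $\Lambda=\SL_2(\KK)^I$ define
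\[
z_k(a)=\bigl(1+a\lambda_k(\iota)N_k\bigr)_{\iota\in I},\qquad Z_k=\{z_k(a)\mid a\in\KK\}.
\]
The next proof uses the quasirandomness argument of Gowers~\cite{Gow08}.

\begin{lem}\label{lem:sl2}
Suppose that $|\KK|$ is sufficiently large in terms of $n$ and $|I|$. Let $\pi$ be a non-trivial irreducible unitary representation of $\Lambda$, and let $e_k$ be the projection onto the $Z_k$-fixed vectors. Then $\|e_1+\dots+e_n\|\leq3$.
\end{lem}

\begin{proof}
We first show that any three of the $Z_k$ generate $\Lambda$. The group that they generate maps onto each factor. Suppose that its projections to $\PSL_2(\KK)$ in coordinates $\iota\neq\iota'$ differ by an automorphism. This automorphism acts $\KK$-linearly on three root subgroups, so it is induced by an element of $\mathrm{PGL}_2(\KK)$ fixing three points of the projective line. It is therefore trivial, and $\lambda_k(\iota)=\lambda_k(\iota')$ for three values of $k$, a contradiction. By Hall's lemma on subdirect products of simple groups, the group maps onto $\PSL_2(\KK)^I$. As $\Lambda$ is perfect, the claim follows.

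Put $q=|\KK|$ and $d=3|I|$. The $\Lambda$-conjugates of $\nu_k=(\lambda_k(\iota)N_k)_{\iota}$ span $\mathfrak{sl}_2(\KK)^I$: conjugating in one coordinate so as to rescale $N_k$, and subtracting, isolates that coordinate. Fix three indices. An increasing chain of subspaces has length at most $d$, so there is a basis of the form $\Ad(g_i)\nu_{k(i)}$, for $1\leq i\leq d$, where each $k(i)$ is one of our three indices and each $g_i$ is a product of at most $d$ elements of our three subgroups. The map
\begin{equation}\label{eq:word}
(b_1,\dots,b_d)\mapsto\prod_i g_i\,z_{k(i)}(b_i)\,g_i^{-1}
\end{equation}
then has differential of rank $d$ at $0$.

Call a word $k_1\dots k_M$ in the letters $1,\dots,n$ \emph{rich} if it contains $(kk'k'')^{d(2d+1)}$ as a subsequence for some three distinct letters. For a rich word, the map $F(a)=z_{k_1}(a_1)\cdots z_{k_M}(a_M)$ specializes to a map of the form~\eqref{eq:word}. Hence some $d\times d$ minor of its Jacobian is a non-zero polynomial. This minor has degree at most $dM$, so it vanishes on a proportion at most $dM/q$ of $\KK^M$. Fixing the $M-d$ variables not involved in the minor and applying B\'ezout's theorem, we see that each fibre of $F$ contains at most $M^dq^{M-d}$ points at which the minor does not vanish.

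The image under $F$ of the uniform probability measure is therefore a sum $\mu'+\mu''$ of positive measures, where $\mu''$ has mass at most $dM/q$ and $\mu'\leq M^dq^{-d}\leq M^d/|\Lambda|$ pointwise. The Plancherel formula gives $\dim\pi\cdot\|\pi(\mu')\|^2\leq M^d$. Since $\dim\pi\geq(q-1)/2$, we obtain
\[
\|e_{k_1}\cdots e_{k_M}\|\leq \epsilon:=dM/q+\bigl(2M^d/(q-1)\bigr)^{1/2}.
\]

Now cut a word, from the left, into shortest segments containing three distinct letters. If there are at least $3d(2d+1)\binom n3$ such segments, then the word is rich. A word that is not rich is thus a concatenation of at most $c$ pieces, each using at most two letters, where $c$ depends only on $n$ and $d$. The number of such words of length $M$ is at most $(n^2(M+1))^c\,2^M$. Choose $M$ so that this is at most $3^M/2$. If $q$ is so large that $n^M\epsilon\leq3^M/2$, then $\|\sum e_k\|^M=\|(\sum e_k)^M\|\leq3^M$.
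\end{proof}

\section{Constructing a hyperbolic Kazhdan group}\label{sec:lattice}

\subsection{The group and its complex}

Fix $\ell$ and $p_0$ as in Theorem~\ref{thm:main}, and choose $n\geq5$ with $2(3/n)^{1/p_0}\leq1/4$.

Let $\FF$ be a finite field of characteristic $\ell$, with $|\FF|>4n^2+1$, that is large enough for Lemma~\ref{lem:sl2} with $|I|=4n+1$. From now on $m_k$, $m_k^\perp$ and $N_k$ are taken over $\FF$. Let $\theta$ generate $\FF^{\ast}$ and put $I=\{1,\theta,\dots,\theta^{4n}\}$. The functions $s\mapsto s^k$, for $1\leq k\leq n$, are injective on $I$. Define
\[
P=\SL_2(\FF)^I,\qquad x_k(a)=(1+as^kN_k)_{s\in I},\qquad X_k=\{x_k(a)\mid a\in\FF\}.
\]

Let $T=\FF^2$ be the additive group of row vectors. Let $\KK$ be a large prime field of characteristic different from $\ell$, and let $m'_k$, $m_k'^{\perp}$ and $N'_k$ be as in Subsection~\ref{sub:sl2} over $\KK$. For a function $a\colon\FF\to\KK$ whose values sum to zero, define
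\[
y_k(a)=\bigl(1+a(\sigma m_k)N'_k\bigr)_{\sigma\in T}\in Q=\SL_2(\KK)^T.
\]
These elements form a subgroup $Y_k$ of $Q$. Note that no non-zero constant function sums to zero. Since $\KK$ is large, some such $a$ is injective and nowhere zero. The multiples of this $a$ give subgroups $Z_k\leq Y_k$ as in Subsection~\ref{sub:sl2}. So, for $\KK$ large enough, the conclusion of Lemma~\ref{lem:sl2} holds for $(Q,Y_k)$ as well as for $(P,X_k)$.

The group $T$ acts faithfully on $Q$ by $(\tw{\tau}{y})_{\sigma}=y_{\sigma+\tau}$. It preserves each $Y_k$, and the action of $\tau$ on $Y_k$ depends only on $\tau m_k$.

\begin{lem}\label{lem:girth}
Let $2\leq r\leq4$, and let $k_1,\dots,k_r$ be indices such that cyclically consecutive ones are distinct. A product of non-trivial elements of $X_{k_1},\dots,X_{k_r}$, in this order, is non-trivial. The same holds for $Y_{k_1},\dots,Y_{k_r}$.
\end{lem}

\begin{proof}
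In $P$, the $s$-coordinate of the product is a matrix polynomial in $s$ of degree exactly $k_1+\dots+k_r\leq4n$. It cannot equal $1$ at all $4n+1$ elements of $I$.

Suppose that $y_{k_1}(a_1)\cdots y_{k_r}(a_r)=1$. After appending trivial factors we may assume that $r=4$, that $k_4\neq k_1\neq k_2\neq k_3$, and that $a_1,a_2\neq0$. Move the last two factors to the right-hand side. In each coordinate $\sigma$ we obtain
\[
m_{k_4}'^{\perp}(1+\alpha_1N'_{k_1})(1+\alpha_2N'_{k_2})\,m'_{k_3}=m_{k_4}'^{\perp}m'_{k_3},\qquad\text{where }\alpha_i=a_i(\sigma m_{k_i}).
\]
The left-hand side is affine in each $\alpha_i$, and the coefficient of $\alpha_1\alpha_2$ is non-zero. As $\sigma$ varies, $(\alpha_1,\alpha_2)$ runs over a product of two sets, each with at least two elements. This is impossible.
\end{proof}

Define
\[
\Gamma=\bigl\langle P,Q\bigm|[X_k,Y_k]=1\text{ for }1\leq k\leq n\bigr\rangle.
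\]
This is the direct limit of a simple complex of groups over $n$ triangles with a common edge. The ends of that edge carry $P$ and $Q$, the third vertex of the $k$th triangle carries $X_k\times Y_k$, its other two edges carry $X_k$ and $Y_k$, and the remaining groups are trivial. Make each triangle hyperbolic, with angle $\pi/5$ at $P$ and $Q$ and angle $\pi/2$ at the third vertex. The local links at $P$ and $Q$ have girth at least $10$ by Lemma~\ref{lem:girth}, and the others are complete bipartite.

The complex of groups therefore satisfies the link condition. By~\cite[Theorem~II.12.28]{BH99} it is developable, and its development $\cX$ is a $\mathrm{CAT}(-1)$ complex on which $\Gamma$ acts properly and cocompactly. In particular, $\Gamma$ is hyperbolic and $P\cap Q=1$. Every edge lies in at least two triangles, so $\cX$ is geodesically complete, and it is clearly not a line. Hence $\Gamma$ is non-elementary. An isometry fixing $\partial\cX$ pointwise fixes a point of $\cX$ and every ray from it, so $\Aut(\cX)$ acts faithfully on $\partial\cX$.

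\begin{prop}\label{prop:fixed}
Every affine isometric action of $\Gamma$ on an $L^p$-space with $2\leq p\leq p_0$ has a fixed point.
\end{prop}

\begin{proof}
Let $(\Lambda,\Lambda_k)$ be $(P,X_k)$ or $(Q,Y_k)$. For a function $\phi$ on $\Lambda$, let $e_k\phi$ be the average of its right translates by $\Lambda_k$, and let $e\phi$ be its mean. Consider the operator $\phi\mapsto(e_k\phi-e\phi)_k$ from $\ell^p(\Lambda)$ to $\ell^p(\Lambda\times\{1,\dots,n\})$, with normalized counting measures. Its norm is at most $(3/n)^{1/2}$ for $p=2$, by Lemma~\ref{lem:sl2}, and at most $2$ for $p=\infty$. By the Riesz--Thorin theorem, its norm is at most $1/4$ for $2\leq p\leq p_0$. By Fubini's theorem, this bound also holds for functions with values in an $L^p$-space.

Write $\alpha^F$ for the barycentre of the orbit of a point $\alpha$ under a finite subgroup $F$. Applying the bound to $g\mapsto g\alpha-\alpha^{\Lambda}$ gives
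\begin{equation}\label{eq:bary}
\frac1n\sum_k\|\alpha^{\Lambda_k}-\alpha^{\Lambda}\|\leq\frac14\|\alpha-\alpha^{\Lambda}\|.
\end{equation}
Now let $\alpha$ be fixed by $P$ and put $\beta=\alpha^Q$. The point $\alpha^{Y_k}$ is fixed by $X_k$, so $\|\beta-\beta^{X_k}\|\leq2\|\beta-\alpha^{Y_k}\|$. Hence
\[
\|\beta-\beta^P\|\leq2\|\beta-\alpha^{Y_k}\|+\|\beta^{X_k}-\beta^P\|.
\]
Averaging over $k$ and using~\eqref{eq:bary} twice, we find that $\|\beta-\beta^P\|\leq\frac23\|\alpha-\beta\|$. The same holds with $P$ and $Q$ interchanged. Taking barycentres alternately for $P$ and $Q$ thus produces a Cauchy sequence, whose limit is fixed by $\Gamma$.
\end{proof}

\subsection{Levels and descendants}\label{sub:levels}

Let $\cG\subseteq\cX$ be the bipartite graph whose vertices are the cosets $\gamma P$, called \emph{points}, and the cosets $\gamma Q$, called \emph{faces}. Its edges are identified with the elements of $\Gamma$, where $\gamma$ joins $\gamma P$ to $\gamma Q$. The edges in a coset $\gamma X_kY_k$ form a complete bipartite subgraph, called a \emph{grid of type $k$}. Each edge lies in $n$ grids, and $\cX$ is obtained from $\cG$ by coning off the grids.

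Two neighbours of a vertex $v$ are \emph{collinear} if some grid contains both of them and $v$. By Lemma~\ref{lem:girth}, the grids through $v$, regarded as lines on the set of neighbours of $v$, form no digons, triangles or quadrilaterals.

Let $o$ be the point $P$. The \emph{level} of a vertex is its distance from $o$ in $\cG$, and $\cB_r$ is the set of vertices of level at most $r$. Each neighbour of a vertex is \emph{upper} or \emph{lower}, according to its level. A vertex is \emph{plain} if it has exactly one lower neighbour, and \emph{compound} if it has several. We call $v$ an \emph{ancestor} of $w$ if $v$ lies on a geodesic from $o$ to $w$, and we write $D(v)$ for the set of such $w$. A set of vertices is \emph{ancestral} if it contains the ancestors of its members. All rays start at $o$ and are geodesic.

\begin{lem}\label{lem:levels}
\begin{enumerate}
\item Each grid has a unique vertex of least level, its \emph{bottom}. The vertices of the other kind lie one level higher and form its \emph{middle}. The remaining vertices lie two levels higher and form its \emph{top}.
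\item A vertex is compound if and only if it lies in the top of a grid. This grid is unique, and its middle is the set of lower neighbours of the vertex.
\item The middle of a grid contains at most one compound vertex.
\item If a vertex has several ancestors of the same level, then they all lie in the middle of one grid.
\end{enumerate}
\end{lem}

\begin{proof}
We claim that if $a\neq b$ are lower neighbours of $v$, then some grid contains $v$, $a$, $b$ and a vertex two levels below $v$. Choose geodesics from $v$ to $o$ through $a$ and through $b$, together with a van Kampen diagram in $\cX$ for the loop that they form, so that the number of triangles is least. The diagram is reduced. Since geodesics are embedded paths, the edges $va$ and $vb$ lie on a disc component bounded by initial segments of the two geodesics, which end at a common vertex $v'$.

The cone vertices are interior to this disc. Merging the triangles around each of them divides the disc into cells. Each cell has at least four sides, and its boundary maps into a grid. Let $c(w)$ be the number of corners of cells at a vertex $w$. Then $c(w)\geq5$ for interior $w$, by the girth of the links. The combinatorial Gauss--Bonnet formula reads
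\[
\sum_{\text{cells}}(4-\text{number of sides})+\sum_{w\text{ interior}}(4-c(w))+\sum_{w\text{ on the boundary}}(2-c(w))=4.
\]

Suppose that $c(w)=1$ for a boundary vertex $w\notin\{v,v',a,b\}$, and let $w^-,w,w^+,w'$ be consecutive vertices of its cell. Grids are complete bipartite, so we may reroute the geodesic through $w'$ instead of $w$. This deletes the cell or shortens it by two sides, contrary to minimality. Thus only $v$, $v'$, $a$ and $b$ contribute positively, and all four must have $c=1$. The cell at $v$ then contains $b$, $v$, $a$ and the vertex following $a$. This proves the claim.

(i) Suppose that a grid $E$ has two vertices $a,b$ of least level, and let $v$ be a vertex of $E$ of the other kind. The grid given by the claim must be $E$, which is absurd. The rest follows because $E$ is complete bipartite.

(ii) By the claim, the lower neighbours of a compound vertex are pairwise collinear. There are no digons or triangles, so they lie in a unique grid through that vertex. Now apply (i).

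(iii) Let $E$ have bottom $b$, and let $v\neq v'$ be compound vertices in its middle. They lie in the tops of grids $E_0$ and $E_0'$, whose bottoms $w$ and $w'$ are lower neighbours of $b$. Either $w=w'$, or $w$ and $w'$ lie in the grid $E_1$ that has $b$ in its top. The vertex $b$ is the bottom of $E$ and lies in the middle of $E_0$ and of $E_0'$. So the grids $E_0$, $E$, $E_0'$, and possibly $E_1$, form a digon, triangle or quadrilateral at $b$, a contradiction.

(iv) Descend one level at a time. The lower neighbours of a single vertex are described by (ii). Suppose that the ancestors of some level lie in the middle of a grid with bottom $b$. By (iii), their lower neighbours are $b$ and those of at most one compound vertex, and the latter include $b$.
\end{proof}

By (ii), a compound upper neighbour of $v$ is collinear with a lower neighbour of $v$. We call an upper neighbour of $v$ \emph{sharp} if it, and every neighbour of $v$ collinear with it, is a plain upper neighbour. Let $O(v)$ be the set of points of $\partial\cG$ that have a neighbourhood in $\overline{\cG}$ whose vertices all lie in $D(v)$. This set is open in $\partial\cG$.

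\begin{lem}\label{lem:sharp}
Let $v$ be a vertex.
\begin{enumerate}
\item There are three pairwise non-collinear sharp upper neighbours of $v$.
\item If $w,w'$ are non-collinear plain upper neighbours of $v$, then $D(w)\cap D(w')=\varnothing$.
\item If $v'$ is a sharp upper neighbour of $v$ and $w\in D(v')$, then $v$ is the only ancestor of $w$ of its level, and every neighbour of $w$ lies in $D(v)$.
\item The set $O(v)$ is non-empty.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $e$ be the number of neighbours of $v$ in a grid through $v$; then $e>n$. The vertex $v$ has at least $e^{10}$ neighbours. Each is collinear with at most $e^2$ of them, and at most $e^5$ are lower or fail to be sharp.

(ii) Otherwise, by Lemma~\ref{lem:levels}(iv), $w$ and $w'$ lie in the middle of a grid, whose bottom must be $v$.

(iii) In the same way, every ancestor of $w$ of the level of $v'$ is collinear with $v'$ at $v$, so its only lower neighbour is $v$. Both assertions follow.

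(iv) Take a ray through $v$ that continues as $v=v_0,v_1,v_2,\dots$, with every step sharp. By (iii), all vertices within distance $m$ of $D(v_m)$ lie in $D(v)$. Let $m$ be large compared with the hyperbolicity constant. If $w$ is close enough to the end of the ray, then a geodesic from $o$ to $w$ passes within distance $m$ of $v_m$, and so $w\in D(v)$.
\end{proof}

\section{\texorpdfstring{Constructing compactly generated simple tdlc groups from $\Gamma$}{Constructing compactly generated simple tdlc groups}}

\subsection{Twisting the faces}

A $T$-valued function $\delta$ on faces is \emph{admissible} at the point $\gamma P$ if there are $\kappa,\phi_s\in T$, for $s\in I$, such that
\[
\delta(\gamma xQ)=\kappa+\sum_{s\in I}\phi_sx_s\qquad\text{for all }x=(x_s)\in P.
\]
Varying one coordinate of $x$ at a time shows that the $\phi_s$ and $\kappa$ are uniquely determined. Admissibility and the \emph{constant} $\kappa$ do not depend on the choice of $\gamma$ in its coset.

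A function on the faces of the grid $\gamma X_kY_k$ is \emph{affine} if it has the form
\[
\gamma x_k(a)Q\mapsto\tau+a\beta m_k^{\perp}
\]
with $\tau\in T$ and $\beta\in\FF$. This too is independent of the choice of $\gamma$, since $X_k$ and $Y_k$ commute. The values of an affine function all act in the same way on $Y_k$.

\begin{lem}\label{lem:local}
Let $u$ be a point, let $f$ be an adjacent face, and let $E_1,\dots,E_n$ be the grids through the edge $uf$.
\begin{enumerate}
\item A function that is admissible at $u$ is affine on each $E_k$.
\item Any affine functions on $E_1,\dots,E_n$ that agree at $f$ extend to a function on the faces at $u$ that is admissible with any prescribed constant.
\item Some non-zero admissible function on the faces at $u$ has constant $0$ and vanishes on every $E_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma$ be the edge $uf$. For an admissible function we have
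\[
\delta(\gamma x_k(a)Q)=\kappa+\sum_s\phi_s+a\Bigl(\sum_ss^k\phi_s\Bigr)m_km_k^{\perp}.
\]
The functions $1,s,\dots,s^n$ are linearly independent on $I$, so the sums $\sum_ss^k\phi_s$ for $0\leq k\leq n$ can be prescribed freely. As $|I|>n+1$, they can all vanish without all the $\phi_s$ vanishing.
\end{proof}

\begin{lem}\label{lem:twist}
Let $\delta$ be admissible at every point, and let $\gamma_0\in\Gamma$. There is a unique map $g\colon\Gamma\to\Gamma$ with $g(1)=\gamma_0$ such that
\begin{equation}\label{eq:twist}
g(\gamma x)=g(\gamma)\,x,\qquad g(\gamma y)=g(\gamma)\,\tw{\delta(\gamma Q)}{y}\qquad(\gamma\in\Gamma,\ x\in P,\ y\in Q).
\end{equation}
It induces automorphisms of $\cX$ and $\cG$.
\end{lem}

\begin{proof}
The rules $(\gamma,\gamma')x=(\gamma x,\gamma'x)$ and $(\gamma,\gamma')y=(\gamma y,\gamma'\,\tw{\delta(\gamma Q)}{y})$ define right actions of $P$ and $Q$ on $\Gamma\times\Gamma$. Since $\delta$ is affine on grids, the actions of $X_k$ and $Y_k$ commute. So $\Gamma$ acts, and the orbit of $(1,\gamma_0)$ is the graph of the required map, which is clearly unique. This map takes each coset of $P$, $Q$, $X_k$, $Y_k$ or $X_kY_k$ bijectively onto a coset of the same subgroup. It thus induces a covering map $\cX\to\cX$, which is an automorphism because $\cX$ is simply connected.
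\end{proof}

Let $H$ be the set of these automorphisms. An element $g\in H$ determines its function $\delta=\delta_g$. Let $\kappa_g(u)$ denote the constant of $\delta_g$ at the point $u$. Composition with an element of $H$ preserves admissibility, and
\begin{equation}\label{eq:cocycle}
\delta_{gh}=\delta_g\circ h+\delta_h,\qquad\kappa_{gh}=\kappa_g\circ h+\kappa_h.
\end{equation}
Therefore $H$ is a group. It is defined by local conditions, so it is closed in $\Aut(\cX)$ and in $\Aut(\cG)$. The elements with $\delta_g=0$ form the lattice $\Gamma$.

For $r\geq1$, let $H(r)$ be the pointwise stabilizer of $\cB_r$ in $H$. By~\eqref{eq:twist}, $H(1)$ is the stabilizer of the edge $1$, and each $H(r)/H(r+1)$ embeds in a power of $T$. So $H(1)$ is a pro-$\ell$ group. Applying~\eqref{eq:twist} along geodesics from $o$ also gives the following.
\begin{equation}\label{eq:agree}
\parbox{0.85\linewidth}{If $g,h\in H(1)$ and $\delta_g=\delta_h$ on the faces in an ancestral set $K$, then $g=h$ on $K$.}
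\end{equation}

For an ancestral set $K$, let $K^+$ consist of the points of $K$ together with the compound points that share the middle of a grid with a point of $K$.

\begin{lem}\label{lem:extend}
Let $K$ be a non-empty ancestral set and let $\kappa$ be any $T$-valued function on points. Let $\delta^0$ be a function on faces that is admissible at each $u\in K^+$, with constant $\kappa(u)$. Then there is $h\in H(1)$ such that $\kappa_h=\kappa$, and $\delta_h=\delta^0$ on every face adjacent to a point of $K$.
\end{lem}

\begin{proof}
We construct $\delta=\delta_h$ level by level, starting with $\delta=\delta^0$ on the faces at $o$. Let $r\geq2$ be even. Suppose that $\delta$ is defined on the faces of level less than $r$ and has the required properties at the points of level less than $r$. For each point $u$ of level $r$ we choose a function $\delta_u$ on the faces at $u$ that is admissible with constant $\kappa(u)$ and agrees with $\delta$ on the lower faces.

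First let $u$ be compound, in the top of a grid $E_0$ with bottom $u_0$. Since $\delta$ is admissible at $u_0$, it is affine on $E_0$, so Lemma~\ref{lem:local} provides $\delta_u$. If $u\in K^+$, then $u_0\in K$. Indeed, $u_0$ is adjacent to every lower face of $u$, and one of these faces lies in $K$. In this case we can, and do, take $\delta_u=\delta^0$.

Next let $E$ be a grid whose middle has level $r$. We choose an affine function $\delta_E$ on $E$ that agrees with $\delta$ at the bottom. If the middle contains a compound point $u$, which is unique by Lemma~\ref{lem:levels}(iii), we take the restriction of $\delta_u$. Otherwise we take the restriction of $\delta^0$ if $E$ contains a point of $K$, and any such function if it does not. In all cases $\delta_E=\delta^0$ whenever $E$ contains a point of $K$.

Finally let $u$ be plain, with lower face $f$. The $n$ grids through $uf$ have bottom $f$, and Lemma~\ref{lem:local} provides $\delta_u$ extending their functions $\delta_E$. If $u\in K$, we take $\delta_u=\delta^0$.

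A face of level $r+1$ either has a single lower point, or lies in the top of a grid $E$ whose middle is its set of lower points. In the second case all the corresponding $\delta_u$ restrict to $\delta_E$. So the functions $\delta_u$ fit together, and the induction continues.
\end{proof}

\subsection{Linear constraints}

Choose distinct non-trivial constant functions $t_1,t_2\in Q=\SL_2(\KK)^T$. They are fixed by $T$ and lie in no $Y_k$. For a function $\kappa$ on points, define
\[
(\Theta\kappa)(\gamma P)=\sum_{x\in P}\kappa(\gamma xt_1P),\qquad(\Xi\kappa)(\gamma P)=\sum_{x\in P}\kappa(\gamma xt_2P).
\]
By~\eqref{eq:twist}, these operators commute with $H$. For $\omega\subseteq\Nat$, let $\cA_\omega$ be the space of $T$-valued functions $\kappa$ on points such that $\Xi\Theta^j\kappa=0$ for all $j\in\omega$. By~\eqref{eq:cocycle},
\[
G_\omega=\{g\in H\mid\kappa_g\in\cA_\omega\}
\]
is a closed subgroup of $H$ containing $\Gamma$.

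Finitely supported $\FF$-valued functions on points pair with $T$-valued functions by summation. Let $\Theta^*$ and $\Xi^*$ be the adjoint operators; they move supports by distance at most $2$. Then $\cA_\omega$ is the annihilator of the space $R_\omega$ of finite sums
\begin{equation}\label{eq:rho}
\rho=\sum_j(\Theta^*)^j\,\Xi^*\psi_j,
\end{equation}
where the $\psi_j$ are finitely supported and $\psi_j=0$ for $j\notin\omega$. By linear algebra, a function $\kappa$ agrees with an element of $\cA_\omega$ on a set $Z$ of points if and only if $\kappa$ annihilates every element of $R_\omega$ supported in $Z$.

Given~\eqref{eq:rho}, put $\rho_i=\sum_{j\geq i}(\Theta^*)^{j-i}\Xi^*\psi_j$, so that
\[
\rho_0=\rho\qquad\text{and}\qquad\rho_i=\Theta^*\rho_{i+1}+\Xi^*\psi_i.
\]
For an ancestral set $K$, let $K'$ be the set of points all of whose plain upper faces lie in $K$. Note that $K'\subseteq K$.

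\begin{lem}\label{lem:branch}
Let $K$ be ancestral. If $\rho_i$ is supported in $K^+$, then $\rho_{i+1}$ and $\psi_i$ are supported in $K'$.
\end{lem}

\begin{proof}
Let $Z$ be the union of the supports of $\rho_{i+1}$ and $\psi_i$. Let $u\in Z$, and let $f$ be a plain upper face of $u$. Choose $w$ of greatest level in $Z\cap(D(f)\cup\{u\})$. If $w=u$, put $f_1=f$; otherwise let $f_1$ be any plain upper face of $w$. Then $D(f_1)\subseteq D(f)$ and $D(f_1)\cap Z=\varnothing$.

Let $\gamma$ be the edge $wf_1$, and put $w_1=\gamma t_1P$ and $w_2=\gamma t_2P$. These points are not collinear with $w$ at $f_1$, so they are plain upper neighbours of $f_1$. In particular, $f_1$ is the only face that either of them shares with $w$.

Any other point sharing a face with $w_1$ or $w_2$ lies in $D(f_1)$. This is clear unless the point is a lower neighbour of a compound upper face of $w_1$ or $w_2$. In that case it lies in a grid with bottom $f_1$.

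It follows that $\rho_i(w_1)=\rho_{i+1}(w)$ and $\rho_i(w_2)=\psi_i(w)$. One of these values is non-zero, so $w_1$ or $w_2$ lies in $K^+$. Being plain, that point lies in $K$, and therefore so does its ancestor $f$.
\end{proof}

\begin{prop}\label{prop:rays}
Let $j\in\Nat$ and $\omega\subseteq\Nat$.
\begin{enumerate}
\item Given $g\in G_{\omega\cap[0,j)}\cap H(1)$ and at most $2^j$ rays, some element of $G_\omega\cap H(1)$ agrees with $g$ on all these rays.
\item If $r\geq1$ and $|\cB_r|\leq2^j$, then some element of $G_{[0,j)}\cap H(r)$ does not lie in $G_{\{j\}}$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a non-empty family of at most $2^j$ rays. Say that a vertex is an ancestor of a ray if it is an ancestor of one of its vertices. Let $K_i$ be the ancestral set of vertices that are ancestors of at least $2^i$ of the rays.

Every point has two non-collinear plain upper faces, and by Lemma~\ref{lem:sharp}(ii) these are not ancestors of a common ray. Hence $K_i'\subseteq K_{i+1}$. If $\rho$ in~\eqref{eq:rho} is supported in $K_0^+$, then Lemma~\ref{lem:branch} shows inductively that $\psi_i$ is supported in $K_{i+1}$. Therefore
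\begin{equation}\label{eq:vanish}
\psi_i=0\quad\text{for all }i\geq j.
\end{equation}

(i) By~\eqref{eq:vanish}, every element of $R_\omega$ supported in $K_0^+$ lies in $R_{\omega\cap[0,j)}$, and so is annihilated by $\kappa_g$. Thus some $\kappa\in\cA_\omega$ agrees with $\kappa_g$ on $K_0^+$. Apply Lemma~\ref{lem:extend} with $K=K_0$ and $\delta^0=\delta_g$, and then use~\eqref{eq:agree}.

(ii) Choose rays covering $\cB_r$. By~\eqref{eq:vanish}, the function $(\Theta^*)^j\Xi^*\one_{\{o\}}$ is not the sum of an element of $R_{[0,j)}$ and a function supported in $\cB_r$. Hence some $\kappa\in\cA_{[0,j)}$ vanishes on $\cB_r$ and satisfies $(\Xi\Theta^j\kappa)(o)\neq0$. Apply Lemma~\ref{lem:extend} with $K=\cB_r$ and $\delta^0=0$.
\end{proof}

\subsection{Simplicity}

Let $S_\omega$ be the subgroup generated by those elements of $G_\omega$ that fix pointwise a neighbourhood in $\overline{\cG}$ of some boundary point. It is normal in $G_\omega$.

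\begin{prop}\label{prop:simple}
For every $\omega\subseteq\Nat$, the group $S_\omega$ is non-discrete, abstractly simple, and open of finite index in $G_\omega$. Every open subgroup of $G_\omega$ is micro-supported on $\partial\cG$.
\end{prop}

\begin{proof}
\emph{Step 1: $S_\omega$ is open.} Start from two non-collinear faces at $o$ and take five sharp steps from each, reaching vertices $v_1$ and $v_2$. By Lemma~\ref{lem:sharp}, the sets $D_1=D(v_1)$ and $D_2=D(v_2)$ are at distance greater than $10$. Let $v_i'$ be a sharp upper neighbour of $v_i$. Let $K$ be the set of ancestors of vertices of $D(v_1')\cup D(v_2')$, and let $A$ be the finite set of ancestors of $v_1$ and $v_2$. Lemma~\ref{lem:sharp}(iii) gives $K\subseteq A\cup D_1\cup D_2$.

Moreover, $K'\subseteq D_1\cup D_2$. Indeed, if a point of $K'$ lay outside $D_1\cup D_2$, then all its plain upper faces would lie in $A$. This is impossible by Lemma~\ref{lem:sharp}(i) and~(ii).

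Choose $r$ with $A\subseteq\cB_r$, and let $g\in G_\omega\cap H(r+5)$. Let $C$ be the set of vertices within distance $4$ of $D_2$, and put $\delta^0=\delta_g\one_C$ and $\kappa^0=\kappa_g\one_C$. A point $u\in K^+$ lies within distance $2$ of $A$, $D_1$ or $D_2$. In the first two cases $\delta^0$ vanishes on the faces at $u$ and $\kappa^0(u)=0$. In the third case these data agree with those of $g$. So $\delta^0$ is admissible at each $u\in K^+$, with constant $\kappa^0(u)$.

Let $\rho\in R_\omega$ be supported in $K^+$. By Lemma~\ref{lem:branch}, all $\psi_i$ and $\rho_{i+1}$ are supported in $D_1\cup D_2$. Hence
\[
\rho_i\one_C=\Theta^*(\rho_{i+1}\one_C)+\Xi^*(\psi_i\one_C)\qquad\text{for all }i\geq0,
\]
and so $\rho\one_C\in R_\omega$. Thus $\kappa_g$ annihilates $\rho\one_C$; equivalently, $\kappa^0$ annihilates $\rho$. Consequently some $\kappa\in\cA_\omega$ agrees with $\kappa^0$ on $K^+$.

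Lemma~\ref{lem:extend} and~\eqref{eq:agree} now give $h\in G_\omega$ that fixes $D(v_1')$ pointwise and agrees with $g$ on $D(v_2')$. By Lemma~\ref{lem:sharp}(iv), both $h$ and $h^{-1}g$ lie in $S_\omega$. So $g\in S_\omega$.

\emph{Step 2: non-discreteness and micro-support.} Let $u$ be a plain point of arbitrarily large level $r$. Take a function on the faces at $u$ as in Lemma~\ref{lem:local}(iii), for the lower face of $u$, and extend it by zero to a function $\delta^0$. Its support consists of plain upper faces of $u$, so $\delta^0$ is admissible with constant $0$ at every point of $\cB_r$. Lemma~\ref{lem:extend} gives an element $g\in G_\omega\cap H(r)$ with $\kappa_g=0$ and with $\delta_g$ non-zero on some face at $u$. So $G_\omega$ and $S_\omega$ are non-discrete.

In particular, some non-trivial $s\in G_\omega$ fixes pointwise an open set $O\subseteq\overline{\cG}$ that meets $\partial\cG$. Let $t\in\Gamma$ be loxodromic with $t^-\in O$. By (H1), the supports of the conjugates $t^ist^{-i}$ shrink to $t^+$, and these conjugates tend to the identity. By (H2), such points $t^+$ are dense. This proves the assertion about micro-support.

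\emph{Step 3: $S_\omega$ has finite index.} For large $r$, the element $g$ of Step~2 lies in $S_\omega$. It fixes all edges at $u$, and it takes a value $\tau\neq0$ on the face of one of them. Conjugating by $\Gamma$, we obtain for every edge $\gamma$ an element of $S_\omega$ that sends $\gamma y$ to $\gamma\,\tw{\tau}{y}$ for all $y\in Q$.

Write $\sim$ for the orbit relation of $S_\omega$ on edges. Then $\gamma\sim\gamma\,y^{-1}\,\tw{\tau}{y}$ for all $\gamma$ and $y$. The elements $y^{-1}\,\tw{\tau}{y}$ generate a normal subgroup of $Q$. As $\tau$ moves every one of the quasisimple factors of $Q$, this subgroup is $Q$. So $\gamma\sim\gamma y$ for all $y\in Q$. By~\eqref{eq:twist}, the relation $\sim$ is also invariant under right multiplication by $P$. By induction on word length, every edge is equivalent to an element of $P$. Thus $S_\omega$ is open and has finitely many orbits on edges, so it has finite index.

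\emph{Step 4: $S_\omega$ is simple.} Let $N$ be a non-trivial normal subgroup of $S_\omega$. If $N$ had bounded orbits, then its fixed set in $\cX$ would be non-empty and $S_\omega$-invariant, hence coarsely dense. Then $N$ would act trivially on the boundary, which is impossible. So $N$ has a non-empty limit set. This set is invariant under the finite-index subgroup $\Gamma\cap S_\omega$ of $\Gamma$, and hence infinite. By (H3), $N$ contains a loxodromic element $t$.

Let $s\in G_\omega$ fix pointwise an open set $O$ that meets $\partial\cG$, and put $J=\overline{\cG}\setminus O$. By (H1) and (H2) for $\Gamma\cap S_\omega$, we may conjugate $t$ so that $t^{\pm}\in O$. After replacing $t$ by a power, the sets $t^iJ$ for $i\geq0$ are pairwise disjoint. The product $\hat s=\prod_{i\geq0}t^ist^{-i}$ then converges in $G_\omega$. It fixes a neighbourhood of $t^-$, so $\hat s\in S_\omega$. Therefore $s=\hat s\,t\,\hat s^{-1}t^{-1}\in N$. Such elements $s$ generate $S_\omega$, so $N=S_\omega$.
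\end{proof}

\section{\texorpdfstring{Distinguishing commensurability in the groups $G_\omega$}{Distinguishing commensurability}}

In this section, blocks and $k$-closures refer to the action on $\partial\cG$. We first show that blocks and vertices determine one another's stabilizers closely enough.

\begin{lem}\label{lem:blocks}
Let $U\leq H(1)$.
\begin{enumerate}
\item For each vertex $v$ there is a block $B_v$ of $U$ whose stabilizer in $U$ fixes $v$.
\item For each block $B$ of $U$ there is a vertex whose stabilizer in $U$ preserves $B$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take sharp steps $v=v_0,v_1,\dots,v_m$, where $m\geq2$ and $v_m$ is a face. Suppose that $g\in U$ and that $gO(v_m)$ meets $O(v_m)$. Then $D(gv_m)$ meets $D(v_m)$, so $g$ fixes $v_0,\dots,v_{m-1}$ by Lemma~\ref{lem:sharp}(iii). It thus fixes an edge at the point $v_{m-1}$. By~\eqref{eq:twist} it fixes all edges at that point, and so it fixes $v_m$. Let $B_v$ be the interior of the closure of $O(v_m)$.

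(ii) Take $\xi\in B$ and a vertex $v$ so far along a ray to $\xi$ that all rays through $v$ end in $B$. If $g\in U$ fixes $v$, then $g\xi\in B$, so $gB=B$.
\end{proof}

\begin{lem}\label{lem:finite}
Let $\omega\subseteq[0,j]$, let $1\leq r\leq2j+4$, and let $W$ be a group with $H(r)\leq W\leq H(1)$. Put $U=W\cap G_\omega$. If $k$ exceeds the number of vertices in every ball of radius $2j+4$, then $U$ acts faithfully on its blocks and $U^{(k)}=U$.
\end{lem}

\begin{proof}
Faithfulness follows from Lemma~\ref{lem:blocks}(i). Let $h\in U^{(k)}$. For a vertex $v$, put $\bar hv=gv$, where $g\in U$ is any element with $gB_v=hB_v$. This does not depend on $g$.

On each ball of radius $2j+4$, the map $\bar h$ agrees with an element of $U$. The equations~\eqref{eq:twist}, admissibility, and the constraints indexed by $\omega$ can all be checked on such balls. So $\bar h\in G_\omega$. Considering the ball $\cB_r$ shows that $\bar h\in W$, and hence $\bar h\in U$.

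Let $B$ be a block and choose a vertex $v$ as in Lemma~\ref{lem:blocks}(ii). Some $g\in U$ agrees with $h$ on $B$ and $B_v$. Then $gv=\bar hv$, and so $hB=gB=\bar hB$.
\end{proof}

Put $k_0=2$ and choose increasing sequences $(j_i)$ and $(k_i)$ recursively, so that $2^{j_i}\geq2k_i$ and so that $k_{i+1}$ exceeds the number of vertices in every ball of radius $2j_i+4$.

\begin{prop}\label{prop:spectrum}
Let $\omega\subseteq\{j_0,j_1,\dots\}$, and let $U$ be an open subgroup of $G_\omega\cap H(1)$. For all sufficiently large $i$,
\[
U^{(k_i)}\neq U^{(k_{i+1})}\quad\Longleftrightarrow\quad j_i\in\omega.
\]
\end{prop}

\begin{proof}
Choose $r\geq1$ with $G_\omega\cap H(r)\leq U$. Since $H(r)$ is normal in $H(1)$, the product $W=UH(r)$ is a group, and $U=W\cap G_\omega$. Put $U_i=W\cap G_{\omega\cap[0,j_i)}$. Let $i\geq1$ be so large that $r\leq2j_{i-1}+4$; then $|\cB_r|\leq k_i$.

Given $g\in U_i$ and $k_i$ boundary points, take rays to those points and at most $k_i$ further rays covering $\cB_r$. By Proposition~\ref{prop:rays}(i), some element of $G_\omega$ agrees with $g$ on all these rays. That element lies in $gH(r)\subseteq W$, and hence in $U$. Thus $U$ and $U_i$ have the same orbits on $k_i$-tuples of boundary points. By Lemmas~\ref{lem:closure} and~\ref{lem:finite}, they have the same blocks and
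\[
U^{(k_i)}=U_i^{(k_i)}=U_i.
\]
The same holds for $i+1$. If $j_i\notin\omega$, then $U_{i+1}=U_i$ by definition. If $j_i\in\omega$, then $U_{i+1}\neq U_i$ by Proposition~\ref{prop:rays}(ii).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Let $\cX$ be the complex of Section~\ref{sec:lattice}. Enumerate the rational numbers as $q_0,q_1,\dots$. For $t\in\mathbb{R}$ put
\[
\omega(t)=\{j_i\mid q_i>t\}\qquad\text{and}\qquad S_t=S_{\omega(t)}.
\]

By Proposition~\ref{prop:simple}, each $S_t$ is non-discrete, abstractly simple, and open of finite index in $G_{\omega(t)}$. It is therefore closed, cocompact and compactly generated. Its open subgroup $S_t\cap H(1)$ is pro-$\ell$. This proves~(i).

If $s<t$, then $\omega(s)\supseteq\omega(t)$, so $S_s\leq S_t$. The group $\Gamma_0=\Gamma\cap S_{\Nat}$ has finite index in $\Gamma$ and lies in every $S_t$, where it is a cocompact lattice. This proves~(iv).

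Let $S_t$ act continuously by affine isometries on an $L^p$-space, with $2\leq p\leq p_0$. Restrict the action to $\Gamma_0$ and induce it to $\Gamma$. The induced action is again on an $L^p$-space, so it has a fixed point by Proposition~\ref{prop:fixed}. Hence $\Gamma_0$ has a fixed point. Since $\Gamma_0$ is cocompact, $S_t$ has a bounded orbit, and it fixes the circumcentre of that orbit. The case $p=2$ is property~(T), by the Delorme--Guichardet theorem~\cite[\S2.12]{BHV08}. This proves~(ii).

Finally, suppose that $S_s$ and $S_t$ are locally isomorphic. Then there are isomorphic open subgroups $U\leq G_{\omega(s)}\cap H(1)$ and $U'\leq G_{\omega(t)}\cap H(1)$. Both act faithfully on $\partial\cG$ and are micro-supported, by Proposition~\ref{prop:simple}. By Theorem~\ref{thm:rubin}, for every $i$ we have $U^{(k_i)}\neq U^{(k_{i+1})}$ if and only if $U'^{(k_i)}\neq U'^{(k_{i+1})}$. Proposition~\ref{prop:spectrum} now shows that $\omega(s)$ and $\omega(t)$ differ by a finite set. So only finitely many rational numbers lie between $s$ and $t$, and $s=t$. This proves~(iii). \qed

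\end{document}
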